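\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\alg}{\mathrm{alg}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}

\begin{document}

\title[Nonlinear Mahler functions of arbitrary order]{Algebraic independence of nonlinear Mahler functions of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p>1$ be rational and let $f$ be a transcendental Puiseux series satisfying
$f(t)^d=Q(f(t),f(t^p),\ldots,f(t^{p^n}))$, where $n$ is arbitrary and $Q$ is a polynomial of degree less than $d$ whose coefficients are algebraic functions. We prove that $f$ is transcendental over the field generated by all solutions of all algebraic Mahler equations in all bases multiplicatively independent from $p$. The arithmetic-geometric mean shows that the bound on the degree is optimal. The result is a case of a linear disjointness theorem for Mahler functions of what we call expanding type. That theorem rests on a structure theorem valid for all algebraic Mahler equations: every relation between independent bases is accounted for by solutions of explicit rational systems, which are meromorphic in the unit disc.
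\end{abstract}

\maketitle

\section{Introduction}

The functional equations to which Mahler applied his transcendence method~\cite{Mah} were nonlinear from the outset, and it is natural to allow them any order and any degree. Let $L$ be the field of formal Puiseux series over $\CC$ and let $K\subseteq L$ be the algebraic closure of $\CC(t)$. Given a rational number $p>1$, we call $f\in L$ a \emph{$p$-Mahler} series if
\begin{equation}\label{eq:general}
P\bigl(f(t),f(t^p),\ldots,f(t^{p^n})\bigr)=0
\end{equation}
for some $n$ and some nonzero $P\in K[X_0,\ldots,X_n]$. The least possible $n$ is the \emph{order} of $f$. The base $1/p$ would define the same class of series.

Loxton and van der Poorten predicted that Mahler functions in multiplicatively independent bases have nothing to do with one another. For linear equations this is now a theorem. Adamczewski and Bell~\cite{AB}, and then Sch\"afke and Singer~\cite{SS}, showed that a common solution is rational. Algebraic independence was proved by Adamczewski, Dreyfus, Hardouin and Wibmer~\cite{ADHW} for two bases and by Adamczewski and Faverjon~\cite{AF} for several. For nonlinear equations, the published results known to us require one of the series to have order one. Zannier~\cite{Za} treated common solutions of two equations of the form $f(t^p)=P(f(t))$. Medvedev, Nguyen and Scanlon~\cite{MNS} showed that if the polynomial $P$ has degree at least two and is not conjugate to a monomial or, up to sign, to a Chebyshev polynomial, then a transcendental solution is independent from all Mahler series in a second base. Our first theorem allows any order and any number of bases.

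\begin{thm}\label{thm:main}
Let $p_1,\ldots,p_r>1$ be pairwise multiplicatively independent rational numbers and let $f_i\in L\smallsetminus K$ be $p_i$-Mahler. Suppose that for each $i<r$ the pair $(f,p)=(f_i,p_i)$ satisfies some equation of the form
\begin{equation}\label{eq:monic}
f(t)^d=Q\bigl(f(t),f(t^p),\ldots,f(t^{p^n})\bigr),\quad Q\in K[X_0,\ldots,X_n],\quad \deg Q<d .
\end{equation}
Then $f_1,\ldots,f_r$ are algebraically independent over $\CC(t)$.
\end{thm}

Here $\deg Q$ is the total degree, and nothing is assumed about the equation of $f_r$. Already for $n=1$, the form~\eqref{eq:monic} includes $f(t^p)=P(f(t))$ for every polynomial $P$ of degree at least two, with no exceptions. The condition $\deg Q<d$ cannot be weakened to $\deg Q\le d$. Indeed, the duplication formulas behind Gauss's arithmetic-geometric mean show that $f=(\sum_{m\in\ZZ}t^{m^2})^2$ satisfies
\[
f(t)^2=2f(t)f(t^2)-\bigl(2f(t^4)-f(t^2)\bigr)^2,
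\]
and this transcendental series, being a modular form, is $q$-Mahler for every $q$.

What matters in~\eqref{eq:monic} is a property of the series rather than the shape of its equation. Let $f$ be $p$-Mahler of order $n$. For $m\ge1$ let $P_m\in K[Y,X_1,\ldots,X_n]$ be the irreducible polynomial, unique up to a scalar, such that
\[
P_m\bigl(f(t),f(t^{p^m}),\ldots,f(t^{p^{m+n-1}})\bigr)=0 .
\]
We say that $f$ is \emph{of expanding type} if $\deg_{X_i}P_m/\deg_YP_m\to0$ as $m\to\infty$, for each $i$. We write $\cA_p$ for the set of $p$-Mahler series and $\cE_p$ for the subset of those of expanding type.

The other series may be much more general too. For a subgroup $\Lambda$ of the multiplicative group $\QQ_+$, call $g\in L$ \emph{$\Lambda$-algebraic} if the family $(g(t^\lambda))_{\lambda\in\Lambda}$ is algebraically dependent over $K$. Call $\Lambda$ \emph{transverse} if $\Lambda\cap p^\ZZ=\{1\}$. Let $\cB_p\subseteq L$ be the algebraic closure of the field generated by all series which are $\Lambda$-algebraic for some transverse $\Lambda$. Thus $\cB_p$ contains $\cA_q$ for every $q$ multiplicatively independent from $p$, as well as the solutions of many equations which mix several bases.

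\begin{thm}\label{thm:disjoint}
The set $\cE_p$ is an algebraically closed field, and $\cE_p$ and $\cB_p$ are linearly disjoint over $K$. The field $\cE_p$ contains the following series.
\begin{enumerate}
\item[(a)] Every solution in $L$ of an equation~\eqref{eq:monic}.
\item[(b)] Every series of order $n$ satisfying an irreducible equation~\eqref{eq:general} whose partial degrees $d_i=\deg_{X_i}P$ obey
$\sqrt{d_0}>\sqrt{d_1}+\cdots+\sqrt{d_n}$.
\item[(c)] The entries of every tuple $f\in L^n$, algebraically independent over $K$, which satisfies a rational system $f(t^p)=\Phi(f(t))$ over $K$ of large topological degree.
\end{enumerate}
\end{thm}

In (c), write $f(t^{p^m})=\Phi_m(f(t))$, and let $\delta_j(m)$ be the degree of the strict preimage under $\Phi_m\colon\PP^n\dashrightarrow\PP^n$ of a general linear subspace of codimension $j$. \emph{Large topological degree} means that $\delta_{n-1}(m)/\delta_n(m)\to0$. The strict inequality in (b) is needed, as the modular equations for the invariant $j$ show.

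The proof in~\cite{MNS} goes through Ritt's theory of polynomial decomposition and the description of skew-invariant curves in~\cite{MS}. Nie and Zhao~\cite{NZ} have recently obtained a related classification for commuting twisted rational maps by means of orbifolds. Both methods are specific to maps of the line. We replace them by a theorem which makes no assumption on the equations. Put $k=\bigcup_N\CC(t^{1/N})$, and call a finite tuple $c$ of elements of $L$ \emph{explicit} if
\begin{equation}\label{eq:explicit}
c(t)=\Psi\bigl(c(t^{\lambda_1}),\ldots,c(t^{\lambda_s})\bigr)
\end{equation}
for some rational numbers $\lambda_i>1$ and some tuple $\Psi$ of rational functions over $k$ whose denominators do not vanish at the indicated point.

\begin{thm}\label{thm:explicit}
The fields $\cA_p$ and $\cB_p$ are linearly disjoint over their intersection. For every $f\in\cA_p\cap\cB_p$ there is an explicit tuple $c$, with entries in $k(f(t^{p^i}):i\in\ZZ)$, such that $f$ is algebraic over $k(c)$.
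\end{thm}

Such a tuple continues meromorphically to the unit disc, in a variable $t^{1/N}$ (Lemma~\ref{lem:mero}). So, whatever its equation, a $p$-Mahler series which has infinitely many branches over the disc is transcendental over $\cB_p$.

We do not determine $\cA_p\cap\cB_p$, which contains all modular forms for congruence groups. Theorem~\ref{thm:disjoint} does not cover linear equations, nor the equations $f(t)=P(f(t^p))$, which appear in~\cite{MNS} as the case of a base less than one. It is a theorem about Puiseux series, and we do not claim it in the axiomatic setting of~\cite{MNS}.

Section~\ref{sec:explicit} contains the proof of Theorem~\ref{thm:explicit}. The tuple $c$ comes from a construction of Chatzidakis and Hrushovski~\cite{CH}, the counterpart for difference fields of the tidy subgroups of Willis~\cite{W1,W2}. We show that it is explicit by comparing the volume of a box with the size of its faces. The model for this step is the fact that a $\ZZ^2$-action in which one generator has finite entropy has entropy zero~\cite{Co}. In Section~\ref{sec:expanding} we show that an explicit tuple of expanding type has bounded Nevanlinna characteristic at archimedean and non-archimedean places alike. A form of Cantor's rationality theorem~\cite{Ca} then gives Theorems~\ref{thm:main} and~\ref{thm:disjoint}. Arithmetic algebraicity criteria were applied earlier to B\"ottcher coordinates by Xie~\cite{Xie}.

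\section{Explicit systems}\label{sec:explicit}

\begin{conv}
We fix the rational number $p>1$. For $\lambda\in\QQ_+$ we let $\sigma_\lambda$ be the automorphism $g(t)\mapsto g(t^\lambda)$ of $L$. It preserves $k$ and $K=k^\alg$. We abbreviate $\sigma_p$ to $\sigma$. For a tuple $a$ and a set $S\subseteq\QQ_+$ we write $a_S$ for the set of entries of the tuples $\sigma_\lambda a$ with $\lambda\in S$. A finitely generated subgroup $\Lambda$ of $\QQ_+$ is free abelian. We fix a basis of it, and write $\Lambda(n)$ for the set of elements whose coordinates lie in $[-n,n]$.
\end{conv}

\subsection{Reduction to the intersection}

Let $M$ be a field containing $k$ to which the action of $\QQ_+$ has been extended. The notion of a $\Lambda$-algebraic element makes sense in $M$. Let $V$ be an $M$-vector space with a semilinear action of $\QQ_+$, and let $V_\Lambda$ be the set of $\omega\in V$ for which the family $(\sigma_\lambda\omega)_{\lambda\in\Lambda}$ is linearly dependent. Since the characteristic is zero, $g\in M$ is $\Lambda$-algebraic if and only if $dg\in(\Omega_{M/k})_\Lambda$.

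\begin{lem}\label{lem:torsion}
Let $\Lambda\subseteq\QQ_+$ be finitely generated of rank $s$.
\begin{enumerate}
\item[(i)] An element $\omega$ lies in $V_\Lambda$ if and only if the span of the $\sigma_\lambda\omega$ with $\lambda\in\Lambda(n)$ has dimension $O(n^{s-1})$.
\item[(ii)] The set $V_\Lambda$ is a $\QQ_+$-stable subspace, and $(V/V_\Lambda)_\Lambda=0$.
\item[(iii)] Let $\Gamma\subseteq\QQ_+$ be a finitely generated group of rank $s+1\ge2$ containing $p$ and $\Lambda$, and let $\Lambda'\subseteq\Gamma$ be transverse. Then $V_{p^\ZZ}\cap V_{\Lambda'}\subseteq V_\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\omega\in V_\Lambda$. After translating a relation so that its least index is $1$, we find a finite set $U\subseteq\Lambda\cap(1,\infty)$ such that $\omega$ is in the span of the $\sigma_u\omega$, $u\in U$. If $\lambda\in\Lambda(n)$ and $\lambda U\subseteq\Lambda(n)$, then $\sigma_\lambda\omega$ is a combination of terms with larger index in $\Lambda(n)$. Only $O(n^{s-1})$ elements of $\Lambda(n)$ fail this condition, and the corresponding terms span. The converse is clear.

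(ii) By (i), $V_\Lambda$ is a subspace. It is stable because $\QQ_+$ is commutative. The skew group ring $M[\Lambda]$ has no zero divisors, since $\Lambda$ is ordered. So if $D\omega\in V_\Lambda$ with $0\ne D\in M[\Lambda]$, then $\omega\in V_\Lambda$.

(iii) We may enlarge $\Lambda'$ to a transverse subgroup of rank $s$. Let $C$ be a finite set of representatives for $\Gamma/p^\ZZ\Lambda'$, and let $\omega\in V_{p^\ZZ}\cap V_{\Lambda'}$. By (i) and (ii), the $\sigma_\gamma\omega$ with $\gamma\in p^\ZZ C$ span a finite-dimensional subspace of $V_{\Lambda'}$. We have $\Lambda(n)\subseteq\Lambda'(bn)\,p^\ZZ C$ for some constant $b$. Hence the $\sigma_\lambda\omega$ with $\lambda\in\Lambda(n)$ span a space of dimension $O(n^{s-1})$, and $\omega\in V_\Lambda$.
\end{proof}

Part (ii), applied to $\Omega_{L/k}$, shows that $\cA_p$ is an algebraically closed field stable under $\QQ_+$.

\begin{lem}\label{lem:onegroup}
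Let $c,g_1,\ldots,g_m\in M$. Suppose that $c$ is $p^\ZZ$-algebraic, that $g_i$ is $\Lambda_i$-algebraic with $\Lambda_i$ transverse, and that $c$ is algebraic over $k(g_1,\ldots,g_m)$. Then $c$ is $\Lambda$-algebraic for some finitely generated transverse $\Lambda$.
\end{lem}

\begin{proof}
We may assume that $p$ and the $\Lambda_i$ lie in a finitely generated group $\Gamma$ of rank $s+1\ge2$. Choose a transverse $\Lambda\subseteq\Gamma$ of rank $s$. Put $V=\Omega_{M/k}$ and $N_j=V_{\Lambda_1}+\cdots+V_{\Lambda_j}$. Since $dc\in V_{p^\ZZ}\cap N_m$, it is enough to prove by induction on $j$ that $V_{p^\ZZ}\cap N_j\subseteq V_\Lambda$. The case $j=0$ is trivial.

Let $\omega\in V_{p^\ZZ}\cap N_j$. Lemma~\ref{lem:torsion}(iii), applied to $V/N_{j-1}$, gives a nonzero $D\in M[\Lambda]$ with $D\omega\in N_{j-1}$. We also have $D\omega\in V_{p^\ZZ}$, so $D\omega\in V_\Lambda$ by induction. By Lemma~\ref{lem:torsion}(ii), $\omega\in V_\Lambda$.
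\end{proof}

The next argument is the familiar recovery of a canonical base from independent copies of a tuple.

\begin{prop}\label{prop:descent}
Let $E$ be an algebraically closed, $\QQ_+$-stable field such that $k\subseteq E\subseteq\cA_p$. Then $E$ and $\cB_p$ are linearly disjoint over $E\cap\cB_p$.
\end{prop}

\begin{proof}
Suppose that $g_0=\sum_{i=1}^nc_ig_i$, where $c_i\in E$, where $g_0,\ldots,g_n\in\cB_p$, and where $g_1,\ldots,g_n$ are linearly independent over $E$. We must show that $c_i\in\cB_p$.

Since $E$ is algebraically closed, the $n$-fold tensor power of $L$ over $E$ is a domain. Let $M$ be its fraction field, with the diagonal action of $\QQ_+$, and write $g^{(j)}$ for the copy of $g\in L$ in the $j$th factor. Then $g_0^{(j)}=\sum_ic_ig_i^{(j)}$ for each $j$. The determinant
\[
\det\bigl(g_i^{(j)}\bigr)_{1\le i,j\le n}=\sum_\pi\operatorname{sgn}(\pi)\,g_{\pi(1)}\otimes\cdots\otimes g_{\pi(n)}
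\]
is nonzero. By Cramer's rule, each $c_i$ is a rational expression in the $g_l^{(j)}$. Lemma~\ref{lem:onegroup}, applied in $M$, shows that $c_i$ is $\Lambda$-algebraic for a transverse $\Lambda$. Thus $c_i\in\cB_p$.
\end{proof}

\subsection{Recovering a series from distant transforms}

The following lemma involves only one automorphism. It is in substance due to Chatzidakis and Hrushovski~\cite{CH}, and we prove the version that we need.

\begin{lem}\label{lem:tidy}
Let $f\in\cA_p$. There are integers $m,\ell\ge1$ and a finite tuple $c$ such that $f$ is algebraic over $k(c)$ and such that, with $F_i=k(\sigma^if,\ldots,\sigma^{i+m}f)$, the entries of $c$ lie in the compositum $F_iF_j$ whenever $i\le-\ell$ and $j\ge\ell$.
\end{lem}

\begin{proof}
For $m$ large, all the $\sigma^if$ with $i\in\ZZ$ are algebraic over $k(f,\ldots,\sigma^mf)$. The degree of $\sigma^{m+1}f$ over that field is non-increasing in $m$. Choose $m$ so that it has reached its final value $e$. Write $F_{[i,j]}=F_iF_{i+1}\cdots F_j$. For $i\le j\le l$ we have
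\[
[F_{[i,l]}:F_{[i,j]}]=e^{l-j}=[F_{[j,l]}:F_j],
\]
so that
\begin{equation}\label{eq:markov}
F_{[i,j]}\text{ and }F_{[j,l]}\text{ are linearly disjoint over }F_j .
\end{equation}
Let $i'\le i\le j\le j'$, and let $U$ be a field with $F_iF_j\subseteq U\subseteq F_{[i,j]}$. Two applications of~\eqref{eq:markov} give
\[
[F_{[i',i]}\,U\,F_{[j,j']}:U]=[F_{[i',i]}:F_i]\,[F_{[j,j']}:F_j].
\]
The right side does not depend on $U$. Take $U=F_iF_j$ and $U=F_{[i,j]}$, and let $T_{i,j}$ be the compositum of all $F_l$ with $l\le i$ or $l\ge j$. We conclude that
\begin{equation}\label{eq:markov2}
F_{[i,j]}\text{ and }T_{i,j}\text{ are linearly disjoint over }F_iF_j .
\end{equation}

For $a,b\ge1$ put $\rho(a,b)=[F_{-a}F_0F_b:F_{-a}F_b]$ and $\mu_a=[F_0F_a:F_0]$. By~\eqref{eq:markov2}, $\rho(a,b)$ is the degree of $F_0T_{-a,b}$ over $T_{-a,b}$, so it is non-decreasing in both variables. By~\eqref{eq:markov} we have $[F_{-a}F_0F_b:F_{-a}]=\mu_a\mu_b$, whence
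\[
\rho(a,b)=\mu_a\mu_b/\mu_{a+b}.
\]
The integers $\rho(a,1)$ are bounded by $[F_0F_1:F_1]$, so they are eventually constant. Therefore $\mu_a=C\delta^a$ for some constants $C,\delta$ and all large $a$. It follows that $\rho(a,b)=C$ for large $a$ and $b$, so $\rho$ is bounded.

By~\eqref{eq:markov2}, the monic minimal polynomial $\Pi_{a,b}$ of $f$ over $F_{-a}F_b$ is also its minimal polynomial over $T_{-a,b}$. Hence $\Pi_{a,b}$ divides $\Pi_{a',b'}$ when $a\le a'$ and $b\le b'$. Since $\deg\Pi_{a,b}\le\rho(a,b)$ is bounded, there is an $\ell$ such that $\Pi_{a,b}=\Pi_{\ell,\ell}$ for all $a,b\ge\ell$. Let $c$ be the tuple of coefficients of $\Pi_{\ell,\ell}$.
\end{proof}

\subsection{Completing the proof of Theorem~\ref{thm:explicit}}

The first assertion is Proposition~\ref{prop:descent} with $E=\cA_p$. Let $f\in\cA_p\cap\cB_p$. If $f\in K$ the empty tuple will do, so assume that $f\notin K$. By Lemma~\ref{lem:onegroup}, $f$ is $\Lambda$-algebraic for a finitely generated transverse group $\Lambda$, necessarily of rank $s\ge1$. Take $m,\ell,c$ from Lemma~\ref{lem:tidy}, and put
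\[
\Gamma=p^\ZZ\times\Lambda,\qquad H=k(\sigma_\gamma c:\gamma\in\Gamma,\ \gamma>1).
\]
If the entries of $c$ lie in $H$, then $c$ is explicit. Suppose that they do not.

Fix an integer $b\ge1$ such that $\Lambda(n)\subseteq[p^{-bn},p^{bn}]$ for all $n$. For $n\ge\ell$ consider the box
\[
S=\{p^{-i}\lambda: bn\le i\le(b+1)n,\ \lambda\in\Lambda(n)\}\subseteq\Gamma\cap(0,1].
\]
As $\Lambda$ is transverse, $|S|\ge n^{s+1}$. We estimate $[H(c_S):H]$ in two ways.

Adjoin the tuples $\sigma_\gamma c$ with $\gamma\in S$ to $H$ in decreasing order of $\gamma$. Just before $\sigma_\gamma c$ is adjoined, the field constructed so far is contained in $\sigma_\gamma H$, which does not contain all the entries of $\sigma_\gamma c$. So each step is a proper extension, and
\begin{equation}\label{eq:lower}
[H(c_S):H]\ge2^{n^{s+1}}.
\end{equation}

For an upper bound, choose a minimal algebraically dependent subfamily of $(\sigma_\lambda f)_{\lambda\in\Lambda}$ and translate it so that its least index is $1$. This gives a nonempty finite set $U\subseteq\Lambda\cap(1,\infty)$ such that $f$ is algebraic over $k(f_U)$. Let $D$ bound the degrees of $f$ over $k(f_U)$ and over $k(c)$. Fix an integer $b'$ with $(\min U)^{b'}>p^{2b+2}$.

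For an integer $j\ge-(b+2)n$, let $W_j$ be the set of products $p^j\lambda u_1\cdots u_h$ with $\lambda\in\Lambda(n)$, $u_i\in U$ and $0\le h\le b'n$. These products lie in a single coset of $\Lambda$, and $|W_j|=O(n^s)$ uniformly in $j$. Every product with $h=b'n$ exceeds $1$. So each $\gamma\in W_j$ satisfies $\gamma>1$ or $\gamma U\subseteq W_j$. In the first case $\sigma_\gamma f$ has degree at most $D$ over $H$. In the second it has degree at most $D$ over the field generated by transforms with larger index in $W_j$. Adjoining in decreasing order again, we get
\[
[H(f_{W_j}):H]\le D^{|W_j|}.
\]

By Lemma~\ref{lem:tidy}, the entries of $\sigma^{-i}c$ lie in $F_{-(b+2)n}F_0$ for $bn\le i\le(b+1)n$. Apply $\sigma_\lambda$ with $\lambda\in\Lambda(n)$. We see that $c_S$ lies in the field generated over $k$ by the sets $f_{W_j}$ for just $2(m+1)$ values of $j$, namely those for which $j$ or $j+(b+2)n$ is in $[0,m]$. Thus $\log[H(c_S):H]=O(n^s)$. This contradicts~\eqref{eq:lower} when $n$ is large. \qed

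\section{Independence for expanding type}\label{sec:expanding}

In view of Section~\ref{sec:explicit}, our main task is to prove the following statement, in which no hypothesis of multiplicative independence remains.

\begin{thm}\label{thm:noexplicit}
If the entries of an explicit tuple belong to $\cE_p$, then they belong to $K$.
\end{thm}

\subsection{Heights}

Let $x=(x_1,\ldots,x_n)$ be a tuple in $L$ which is algebraically independent over $k$. Regard $k(x)$ as a rational function field in the single variable $x_i$, and let $h_{x,i}$ be the corresponding absolute logarithmic Weil height on $k(x)^\alg$. Put $h_x=\sum_ih_{x,i}$. On any finite extension of $k(x)$, the height $h_x(y)$ is a weighted sum of terms $\log^+|y|_w$, where the absolute values $w$ are non-archimedean, are trivial on elements of $K$, and satisfy the product formula. If $P(y,x)=0$ with $P$ irreducible over $k$, or over $K$, then Gauss's lemma gives
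\[
h_x(y)=\sum_i\deg_{X_i}P\big/\deg_YP .
\]
In particular $h_x(y)$ does not change when $x$ is enlarged, and $h_{\sigma_\lambda x}(\sigma_\lambda y)=h_x(y)$.

The next lemma turns a statement about degrees into an identity, which can then be used with other kinds of height. It is an elementary form of Siu's bigness criterion. For curves, the construction is the one used by Habegger~\cite{Ha}.

\begin{lem}\label{lem:siegel}
Let $k_0$ be $k$ or $K$, and let $x$ be as above. Suppose that $P(y,x)=0$, where $P\in k_0[Y,X_1,\ldots,X_n]$ is irreducible, of degree $d_0$ in $Y$ and $d_i$ in $X_i$. Let $\kappa_i>0$ satisfy $\sum_{i=1}^nd_i/\kappa_i<d_0$. Then there are $N>d_0$ and $A,B\in k_0[Y,X]$, of degree less than $d_0$ in $Y$ and at most $\kappa_i(N-d_0)$ in $X_i$, such that
\begin{equation}\label{eq:siegel}
B(y,x)\ne0\quad\text{and}\quad y^N=A(y,x)/B(y,x).
\end{equation}
Consequently, for every height $h=h_z$ defined at $x_1,\ldots,x_n$,
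\begin{equation}\label{eq:compare}
h(y)\le\sum_i\kappa_ih(x_i),\qquad\text{and hence}\qquad h(y)\le h_x(y)\sum_ih(x_i).
\end{equation}
\end{lem}

\begin{proof}
Let $N$ be large, and put $M_i=\lfloor\kappa_i(N-d_0)\rfloor+1$ and $M=\prod M_i$. The pairs $(A,B)$ with the stated degrees form a space of dimension $2d_0M$. The polynomial $A-Y^NB$ lies in the space of polynomials of degree less than $N+d_0$ in $Y$ and less than $M_i$ in $X_i$. Modulo the multiples of $P$, this last space has dimension
\[
(N+d_0)M-N\prod_i(M_i-d_i)\le M\Bigl(d_0+N\sum_i\frac{d_i}{M_i}\Bigr)<2d_0M .
\]
So $A(y,x)=y^NB(y,x)$ for some $(A,B)\ne(0,0)$. Since $y$ has degree $d_0$ over $k_0(x)$, the vanishing of $B(y,x)$ would force $B=0$ and then $A=0$. This proves~\eqref{eq:siegel}.

The product formula now gives $Nh(y)\le d_0h(y)+(N-d_0)\sum\kappa_ih(x_i)$, which is the first inequality in~\eqref{eq:compare}. For the second, take all $\kappa_i$ equal and let them decrease to $h_x(y)$.
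\end{proof}

\begin{prop}\label{prop:field}
Let $f\in\cA_p$, and let $z$ be any finite algebraically independent tuple over which all the $\sigma^if$ are algebraic. Then $f\in\cE_p$ if and only if $h_z(\sigma^{-m}f)\to0$ as $m\to\infty$. The set $\cE_p$ is an algebraically closed field containing $K$ and stable under $\QQ_+$, and it contains the series listed in Theorem~\ref{thm:disjoint}.
\end{prop}

\begin{proof}
Let $f$ have order $n$ and put $x=(f,\ldots,\sigma^{n-1}f)$. As $h_x(\sigma^{-m}f)=h_{\sigma^mx}(f)$, the first assertion for $z=x$ is the definition of $\cE_p$. For general $z$, extend $x$ to a transcendence basis $x'$ of $k(z)^\alg$. By~\eqref{eq:compare}, each of $h_z$ and $h_{x'}$ is bounded by a multiple of the other, and $h_{x'}$ extends $h_x$. The first assertion follows, and so does stability under $\QQ_+$.

Suppose that $y$ is algebraic over $k(g_1,\ldots,g_s)$ with $g_i\in\cE_p$. We may assume that $g=(g_1,\ldots,g_s)$ is algebraically independent. Then $y\in\cA_p$, and for a suitable $z$, inequality~\eqref{eq:compare} gives
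\[
h_z(\sigma^{-m}y)\le h_g(y)\sum_ih_z(\sigma^{-m}g_i)\longrightarrow0 .
\]
So $\cE_p$ is an algebraically closed field containing $K$. We turn to the three classes, where we may assume that $n\ge1$.

(a) Put $\vartheta=(d-1)/d$. For one of the absolute values $w$ defining $h_z$, let $u_j=\log^+|\sigma^jf|_w$. The transforms of~\eqref{eq:monic} give $u_j\le\vartheta\max(u_j,\ldots,u_{j+n})$, and hence $u_j\le\vartheta\max(u_{j+1},\ldots,u_{j+n})$. By induction, $u_{-m}\le\vartheta^{m/n}(u_0+\cdots+u_{n-1})$ for $m\ge1$. Summing over $w$ shows that $h_z(\sigma^{-m}f)\to0$.

(b) Put $\kappa_i=\sqrt{d_i/d_0}+\varepsilon$. For small $\varepsilon>0$ we have $\sum\kappa_i<1$ and $\sum d_i/\kappa_i<d_0$. By~\eqref{eq:compare}, $h_z(\sigma^jf)\le\sum_{i=1}^n\kappa_ih_z(\sigma^{j+i}f)$ for every $j$. So $h_z(\sigma^jf)\to0$ as $j\to-\infty$.

(c) Put $x=\sigma^mf=\Phi_m(f)$, so that $[K(f):K(x)]=\delta_n(m)$. For an entry $f_l$ of $f$, the number $\delta_n(m)h_{x,i}(f_l)$ is the degree of the coordinate function $f_l$ on the generic fibre of $(x_j)_{j\ne i}$. That fibre is the strict preimage of a line under $\Phi_m$, so it has degree at most $\delta_{n-1}(m)$. Thus $h_f(\sigma^{-m}f_l)=h_x(f_l)\le n\,\delta_{n-1}(m)/\delta_n(m)\to0$.
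\end{proof}

\subsection{A rationality criterion}

Our series have complex coefficients, so we need a product formula over a finitely generated ring. Let $R\subseteq\CC$ be such a ring, with fraction field $F$. By a \emph{bounded family} for $R$ we mean a set $\Sigma$ of nontrivial absolute values on $F$, each either non-archimedean or induced by an embedding into $\CC$, such that $\sup_{v\in\Sigma}|b|_v<\infty$ for every $b\in R$. The following lemma uses the places which underlie Moriwaki's heights~\cite{Mo}.

\begin{lem}\label{lem:places}
There is a bounded family $\Sigma$ for $R$ with the following property. Suppose that $b_n\in R$, that $\sup_{n\ge1,\,v\in\Sigma}|b_n|_v^{1/n}<\infty$, and that $|b_n|_v^{1/n}\to0$ for each archimedean $v\in\Sigma$. Then $b_n=0$ for all large $n$.
\end{lem}

\begin{proof}
Choose a transcendence basis $\theta=(\theta_1,\ldots,\theta_s)$ of $F$ over $\QQ$ and a nonzero $\Delta\in\ZZ[\theta]$ such that every element of $R$ is integral over $R_0=\ZZ[\theta,1/\Delta]$. We may assume that $\Delta$ has no zero on the unit torus $\mathbb T^s$. To arrange this, pick $a\in\ZZ^s$ with $\Delta(a)\ne0$ and a large integer $N$, and replace $\theta$ by $\theta'=N(\theta-a)$ and $\Delta$ by $N^{1+\deg\Delta}\Delta(a+\theta'/N)$. This only enlarges $R_0$.

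Let $\Sigma$ consist of the absolute values induced by the embeddings $\phi\colon F\to\CC$ with $\phi(\theta)\in\mathbb T^s$, together with the finitely many extensions to $F$ of the absolute values $e^{-\ord_\pi}$, where $\pi$ runs over the prime factors of $\Delta$ in $\ZZ[\theta]$. By integrality, $\Sigma$ is a bounded family.

The norm of $b_n$ from $F$ to $\QQ(\theta)$ lies in $R_0$. By the bound at the non-archimedean members of $\Sigma$, there is an integer $C$ such that $G_n=\Delta^{Cn}\operatorname{Norm}(b_n)$ lies in $\ZZ[\theta]$ for all $n$. Almost every $\zeta\in\mathbb T^s$ has algebraically independent coordinates, and then $G_n(\zeta)=\Delta(\zeta)^{Cn}\prod_{\phi(\theta)=\zeta}\phi(b_n)$. So almost everywhere the functions $\frac1n\log|G_n|$ are uniformly bounded above and tend to $-\infty$. By Fatou's lemma their integrals over $\mathbb T^s$ tend to $-\infty$. The logarithmic Mahler measure of a nonzero integer polynomial is non-negative, so $G_n=0$ for large $n$.
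\end{proof}

Let $v$ belong to a bounded family, and let $\CC_v$ be the completed algebraic closure of the completion of $F$ at $v$. A function on an open disc of $\CC_v$ is meromorphic if it is a quotient of convergent power series on each smaller closed disc. For $0<\rho\le1$, let $\cM_v(\rho)$ be the field of Puiseux series $g\in\bigcup_NF((t^{1/N}))$ for which $g(s^N)$ is meromorphic on $|s|_v<\rho^{1/N}$. The choice of $N$ is immaterial, as one sees by multiplying a denominator by its conjugates under the roots of unity. We have $\sigma_\lambda\cM_v(\rho)=\cM_v(\rho^{1/\lambda})$.

For a Laurent series $g\in\cM_v(1)$ and $0<r<1$, define the Nevanlinna characteristic
\[
T_v(r,g)=\int_{|t|=r}\log^+|g|_v+\sum_{0<|a|_v<r}\max(0,-\ord_ag)\log\frac r{|a|_v}.
\]
The integral denotes the mean over the circle if $v$ is archimedean, and evaluation at the Gauss norm of radius $r$ otherwise. Since $T_v(r,g(t^N))=T_v(r^N,g)$, the definition extends to all of $\cM_v(1)$, with
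\begin{equation}\label{eq:scale}
T_v(r,\sigma_\lambda g)=T_v(r^\lambda,g).
\end{equation}
If $g\ne0$ has lowest term $g_*t^{\ord g}$, Jensen's formula reads
\begin{equation}\label{eq:jensen}
\int_{|t|=r}\log|g|_v-\sum_{0<|a|_v<r}\ord_a(g)\log\frac r{|a|_v}=\log|g_*|_v+\ord(g)\log r .
\end{equation}

For $R=\ZZ$ the next proposition is Cantor's theorem~\cite{Ca}, and we follow his method.

\begin{prop}\label{prop:cantor}
Let $\Sigma$ be as in Lemma~\ref{lem:places}, and let $g=\sum g_it^i\in R[[t]]$ belong to $\cM_v(1)$ for every $v\in\Sigma$. Suppose that there are constants $T$ and $r_0<1$ such that $T_v(r,g)\le T$ for all $v\in\Sigma$ and $r_0\le r<1$. Then $g$ is rational.
\end{prop}

\begin{proof}
Put $b_n=\det(g_{i+j+1})_{0\le i,j<n}\in R$. By Kronecker's criterion~\cite[Ch.~I]{Sa}, it is enough to show that $b_n=0$ for large $n$. We check the hypotheses of Lemma~\ref{lem:places}.

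For a power series $u=\sum u_it^i$ write $u^{[i]}=\sum_ju_{i+j+1}t^j$. Suppose that $g=u/w$ with $w(0)=1$. Then
\[
w(s)w(t)\sum_{i,j}g_{i+j+1}s^it^j=\frac{u(s)w(t)-u(t)w(s)}{s-t}=\sum_is^i\bigl(wu^{[i]}-uw^{[i]}\bigr)(t).
\]
Multiplication by $w(s)w(t)$ acts on the matrix of coefficients by unitriangular row and column operations. So $b_n$ is the determinant of the matrix whose $i$th row, for $0\le i<n$, consists of the first $n$ coefficients of $wu^{[i]}-uw^{[i]}$.

Let $v$ be archimedean. Nevanlinna's factorization~\cite[Ch.~VII]{Ne} provides $u$ and $w$ which are holomorphic and bounded by $e^T$ on the unit disc. Indeed, on $|t|<r$ let $w_r$ be the Blaschke product of the poles of $g$, multiplied by the outer function with boundary modulus $1/\max(1,|g|)$. Then $|w_r|\le1$, $|w_rg|\le1$ and $|w_r(0)|=e^{-T_v(r,g)}$, and we take for $w$ a normal limit of $w_r/w_r(0)$ as $r\to1$. The $i$th row now has Euclidean norm at most $e^T(\|u^{[i]}\|_2+\|w^{[i]}\|_2)$. This is at most $2e^{2T}$ and tends to $0$ as $i\to\infty$. By Hadamard's inequality, $|b_n|_v^{1/n}\le2e^{2T}$ and $|b_n|_v^{1/n}\to0$.

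Let $v$ be non-archimedean. Take $r\in[r_0,1)$ in the value group of $\CC_v$, and let $w=\prod(1-t/a)$, the product running over the poles of $g$ in $|t|_v\le r$ with multiplicities. Both $w$ and $u=wg$ converge on that disc and have Gauss norm at most $e^T$. So the $(i,j)$ entry of our matrix has absolute value at most $e^{2T}r^{-i-j-1}$, and $|b_n|_v\le e^{2nT}r^{-n^2}$. Letting $r\to1$ gives $|b_n|_v^{1/n}\le e^{2T}$.
\end{proof}

\subsection{The growth of an explicit tuple}

Convergence of formal solutions of algebraic Mahler equations goes back to B\'ezivin~\cite{Be}. We need it uniformly in the absolute value. Below, ``for $R$ large enough'' means for every finitely generated subring of $\CC$ containing a certain finite set.

\begin{lem}\label{lem:eisenstein}
Let $g=\sum_eg_et^e\in\cA_p$. For $R$ large enough, all the $g_e$ lie in $R$, and for every bounded family $\Sigma$ there is $\rho\in(0,1)$ such that $\sup_{v\in\Sigma}\sum_e|g_e|_v\rho^e<\infty$.
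\end{lem}

\begin{proof}
After multiplying by a power of $t$ we may assume that $\ord g\ge0$. The series $g$ is algebraic over $k(\sigma g,\ldots,\sigma^ng)$ for some $n$. Clearing denominators in its minimal polynomial, we find $P\in\CC[t^{1/N}][X_0,\ldots,X_n]$ which vanishes at $(g,\ldots,\sigma^ng)$ while $\partial P/\partial X_0$ takes a nonzero value there. Let $bt^\nu$ be the lowest term of that value.

Choose an integer $M$ with $\min(p,2)M>M+\nu$. Write $g=\tilde g+t^My$, where $\tilde g$ is a finite sum and $\ord y>0$. Expand $P$ about $(\tilde g,\ldots,\sigma^n\tilde g)$ and divide by $bt^{M+\nu}$. We obtain
\[
y=G(y,\sigma y,\ldots,\sigma^ny),
\]
where $G$ is a finite sum of terms $at^\epsilon X_0^{i_0}\cdots X_n^{i_n}$ with $a\in\CC$ and $\epsilon>0$. For the terms involving some $X_i$, positivity of $\epsilon$ comes from the choice of $M$. For the others it then follows from $\ord y>0$.

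Hence $y$ is the $t$-adic limit of the finite sums defined by $y_0=0$ and $y_{j+1}=G(y_j,\ldots,\sigma^ny_j)$. Let $R$ contain the coefficients of $\tilde g$ and of $G$. Given $\Sigma$, choose $\rho<1$ so that $\sum|a|_v\rho^\epsilon\le1$ for all $v\in\Sigma$, the sum running over the terms of $G$. On series with non-negative exponents, the norm $\|\sum a_et^e\|=\sum|a_e|_v\rho^e$ is submultiplicative and is not increased by $\sigma$. By induction $\|y_j\|\le1$ for all $j$, so $\|y\|\le1$.
\end{proof}

\begin{lem}\label{lem:mero}
Let $c$ be an explicit tuple with entries in $\cA_p$. For $R$ large enough and every $v$ in a bounded family, the entries of $c$ lie in $\cM_v(1)$.
\end{lem}

\begin{proof}
Let $R$ be large enough for Lemma~\ref{lem:eisenstein} to apply to the entries of $c$, and let it contain the complex numbers occurring in~\eqref{eq:explicit}. The entries of $c$ lie in $\cM_v(\rho)$ for some $\rho>0$. By~\eqref{eq:explicit} they then lie in $\cM_v(\rho^{1/\lambda})$, where $\lambda=\min\lambda_i>1$. Iterate.
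\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noexplicit}]
Let $c$ be explicit with entries in $\cE_p$. The field $k(\sigma^jc:j\in\ZZ)$ is contained in $\cE_p$ and has finite transcendence degree $n$ over $k$. Suppose that $n\ge1$, and let $x=(x_1,\ldots,x_n)$ be a transcendence basis contained in this field.

By Proposition~\ref{prop:field} there is $m\ge1$ such that the series $y_i=\sigma^{-m}x_i$ satisfy $h_x(y_i)<1/(2n)$. Apply Lemma~\ref{lem:siegel} to each $y_i$, with $k_0=k$ and all $\kappa_j=1/(2n)$. We get identities
\[
y_i^{N_i}=\alpha_i/\beta_i,\qquad\alpha_i=A_i(y_i,x),\quad\beta_i=B_i(y_i,x)\ne0,
\]
where $A_i$ and $B_i$ have degree less than some $d_i<N_i$ in $Y$ and at most $(N_i-d_i)/(2n)$ in each $X_j$. After clearing denominators, their coefficients are polynomials in a root of $t$.

Choose $R$ large enough for Lemma~\ref{lem:eisenstein} to apply to the $x_i$ and for Lemma~\ref{lem:mero} to apply to $c$. Let it also contain the complex numbers occurring in the $A_i$, in the $B_i$ and in expressions for the $x_i$ in terms of the $\sigma^jc$, as well as the inverses of the lowest coefficients $(\beta_i)_*$. Let $\Sigma$ be given by Lemma~\ref{lem:places}. All the series $x_i,y_i,\alpha_i,\beta_i$ lie in $\cM_v(1)$ for $v\in\Sigma$. Put
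\[
\Theta_v(r)=\sum_{i=1}^nT_v(r,x_i),\qquad q=p^m .
\]
By Lemma~\ref{lem:eisenstein} there are $\rho\in(0,1)$ and $C_0$ such that $\Theta_v(r)\le C_0$ for all $v\in\Sigma$ and $\rho^q\le r\le\rho$.

We estimate $T_v(r,y_i)$, working in a variable $t^{1/N}$ in which all these series are Laurent series. We have
\[
\log^+|\alpha_i/\beta_i|_v=\log\max(|\alpha_i|_v,|\beta_i|_v)-\log|\beta_i|_v ,
\]
and the same identity holds with $-\ord_a$ in place of $\log|\cdot|_v$. Bound the first term on the right by means of the degrees of $A_i$ and $B_i$, and sum the second by~\eqref{eq:jensen}. This gives
\[
N_iT_v(r,y_i)\le d_iT_v(r,y_i)+\frac{N_i-d_i}{2n}\,\Theta_v(r)+C_1-\log|(\beta_i)_*|_v-\ord(\beta_i)\log r ,
\]
where $C_1$ accounts for the coefficients of $A_i$ and $B_i$. Since $\Sigma$ is bounded and $(\beta_i)_*^{-1}\in R$, the last three terms are bounded above uniformly for $v\in\Sigma$ and $\rho^q\le r<1$. By~\eqref{eq:scale}, $T_v(r,y_i)=T_v(r^{1/q},x_i)$. Dividing by $N_i-d_i$ and summing over $i$, we find
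\[
\Theta_v(r^{1/q})\le\tfrac12\Theta_v(r)+C_2\qquad(v\in\Sigma,\ \rho^q\le r<1).
\]
By induction, $\Theta_v(r)\le\max(C_0,2C_2)$ for all $v\in\Sigma$ and $\rho^q\le r<1$.

For suitable positive integers $a$ and $N$, the series $t^ax_1(t^N)$ lies in $R[[t]]$, and it satisfies the hypotheses of Proposition~\ref{prop:cantor}. So it is rational, which contradicts the transcendence of $x_1$.
\end{proof}

\subsection{Completing the proofs of Theorems~\ref{thm:main} and~\ref{thm:disjoint}}

\begin{proof}[Proof of Theorem~\ref{thm:disjoint}]
Everything except linear disjointness is contained in Proposition~\ref{prop:field}. That proposition also allows us to apply Proposition~\ref{prop:descent} to $E=\cE_p$, so it remains to show that $\cE_p\cap\cB_p=K$. Let $f$ belong to this intersection. By Theorem~\ref{thm:explicit}, $f$ is algebraic over $k(c)$ for an explicit tuple $c$ with entries in $k(\sigma^if:i\in\ZZ)\subseteq\cE_p$. By Theorem~\ref{thm:noexplicit} these entries lie in $K$. Hence $f\in K$.
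\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $i<r$. By Theorem~\ref{thm:disjoint}, $f_i\in\cE_{p_i}\smallsetminus K$, and therefore $f_i\notin\cB_{p_i}$. The algebraically closed field $\cB_{p_i}$ contains $K(f_{i+1},\ldots,f_r)$, so $f_i$ is transcendental over $K(f_{i+1},\ldots,f_r)$. As $f_r$ is transcendental over $K$, the series $f_1,\ldots,f_r$ are algebraically independent over $K$.
\end{proof}

\end{document}
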